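\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\und}{d_{\cc^0}}
\DeclareMathOperator{\size}{Size}
\DeclareMathOperator{\supp}{Supp}

\begin{document}

\title{Quantitative $h$-principle and $\cc^0$ symplectic flexibility\\ in codimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Hamiltonian isotopy extension theorem with $\cc^0$ control for nowhere coisotropic submanifolds of codimension at least $3$, and deduce a quantitative $h$-principle for all compact subcritical isotropic submanifolds. As an application, the two ends of any isotopy of nowhere coisotropic embeddings of codimension at least $3$ are related by a Hamiltonian homeomorphism. This settles the last open case of the relative Eliashberg-Gromov question of Buhovsky and Opshtein.
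\end{abstract}

\section{Introduction}

A $\cc^0$-dense $h$-principle controls the motion of a submanifold, but says nothing about the ambient isotopy that produces this motion. In $\cc^0$ symplectic geometry it is the ambient isotopy that must be small. Buhovsky and Opshtein introduced quantitative $h$-principles to obtain this control, first for symplectic $2$-discs \cite{BO1} and then for subcritical isotropic discs \cite{BO2}. By \cite[Theorem 1]{BO2}, if two subcritical isotropic discs in an open subset of $\C^n$ are joined by a homotopy of size less than $\eps$, then they are joined by an ambient Hamiltonian isotopy of size less than $2\eps$. There is also a version for curves, with small energy, by Buhovsky, Humili\`ere and Seyfaddini \cite{BHS}, and a contact version for discs and circles by Stoki\'c \cite{St}.

In this paper we remove the restrictions on the topology, improve the estimate, and replace isotropy by a much weaker condition. For a homotopy $\rho=(\rho_t)$ with values in a metric space and an integer $m\geq1$, put
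$$
\size_m(\rho):=\sup\Big\{\sum_{i=1}^m \und(\rho_{s_i},\rho_{t_i})\ \Big|\ 0\leq s_1\leq t_1\leq s_2\leq\dots\leq t_m\leq 1\Big\}.
$$
Then $\size:=\size_1$ is the usual size, namely the supremum of the diameters of the trajectories, and $\size_m\leq m\size$.

\begin{thm}[Quantitative $h$-principle for compact isotropic manifolds]\label{thm:iso}
Let $(M^{2n},\om)$ be a symplectic manifold with $n\geq 2$, and $N$ a compact manifold of dimension $k<n$. Let $\rho$ be a homotopy between isotropic embeddings $u_0,u_1:N\to M$. Assume that:
\begin{itemize}
\item[(i)] $\rho$ is covered by a homotopy from $du_0$ to $du_1$ through fibrewise injective bundle maps $TN\to TM$ with isotropic images;
\item[(ii)] $\rho$ has zero flux: every loop in $N$ sweeps out a cylinder of zero symplectic area.
\end{itemize}
Then for every $\delta>0$ there is a compactly supported Hamiltonian isotopy $(\Psi^t)$ of energy less than $\delta$ such that $\Psi^1\circ u_0=u_1$, $\und(\Psi^t\circ u_0,\rho_t)<\delta$ for all $t$, and
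$$
\size(\Psi)<\begin{cases}\size(\rho)+\delta&\text{if }k\leq n-2,\\ \size_2(\rho)+\delta&\text{if }k=n-1.\end{cases}
$$
\end{thm}

Conditions (i) and (ii) are necessary, and they always hold for discs. So we recover \cite[Theorem 1]{BO2}, whose case $n=1$ is trivial, with $\eps$ in place of $2\eps$ when $k\leq n-2$. For discs in a convex open subset of $\C^n$ and any $k<n$, the linear homotopy gives the optimal bound $\size(\Psi)<\und(u_0,u_1)+\delta$. For general $M$ and $N$, a factor $2$ is unavoidable when $k=n-1$ (remark \ref{rk:two}).

Theorem \ref{thm:iso} comes from our main result, which holds far beyond the subcritical range. A submanifold is \emph{nowhere coisotropic} if none of its tangent spaces is coisotropic. The rank of $\om$ on it need not be constant. Examples are all submanifolds of dimension less than $n$, and all submanifolds of a symplectic submanifold of codimension $2$. For $k\leq 2n-3$ we set
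$$
\kappa:=1+\Big\lfloor \frac{k}{2n-k-2}\Big\rfloor .
$$

\begin{thm}[Controlled isotopy extension]\label{thm:ext}
Let $N\subset M^{2n}$ be a properly embedded, nowhere coisotropic submanifold of dimension $k\leq 2n-3$. Let $(\phi^t)$ be a compactly supported Hamiltonian isotopy and $\delta>0$. There are compactly supported Hamiltonian isotopies $(\Phi^t)$ and $(\Psi^t)$, both of size less than $\size_\kappa(\phi_{|N})+\delta$, such that:
\begin{itemize}
\item[a)] $\Phi^t=\phi^t$ on a neighbourhood of $N$, for all $t$;
\item[b)] $\Psi^1=\Phi^1$, $\und(\Psi^t,\Phi^t)<\delta$ for all $t$, and $(\Psi^t)$ has energy less than $\delta$.
\end{itemize}
\end{thm}

If continuous Hamiltonian flows (hameotopies) are allowed, the motion of $N$ no longer has to respect the symplectic form at all.

\begin{thm}\label{thm:homeo}
Let $u_t:N\to M^{2n}$ be an isotopy of nowhere coisotropic embeddings of a manifold of dimension $k\leq 2n-3$, and $\delta>0$. There is a hameotopy $(h^t)$ of energy less than $\delta$ such that
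$$
h^1\circ u_0=u_1,\qquad \und(h^t\circ u_0,u_t)<\delta\ \text{ for all }t,\qquad \size(h)<\size_\kappa(u)+\delta.
$$
Moreover, $h^1$ restricts to a symplectic diffeomorphism $M\setminus u_0(N)\to M\setminus u_1(N)$.
\end{thm}

For instance, if $k<n$ and $n\geq 2$, any two homotopic embeddings of a compact $k$-manifold are isotopic by general position, hence related by a Hamiltonian homeomorphism. For a $2$-disc in $\C^3$ this gives \cite[Theorem 2]{BO2}. Theorem \ref{thm:homeo} also contains the squeezing of symplectic polydiscs of codimension $4$ \cite[Theorem 1]{BO1}. It applies to $\C^{n-2}\times\R\times\{0\}\subset\C^n$ as well, which is the case left open in \cite{BO1,BO2}. Theorems \ref{thm:ext} and \ref{thm:homeo} both fail in codimension $2$ (remark \ref{rk:codim}).

Unlike the proofs in \cite{BO1,BO2,St}, ours uses no induction over skeleta. We move $N$ by Hamiltonians that vanish on it, and truncate them. In the limit, a point of $M$ is at each moment either at rest or carried by $N$. A dimension count shows that generically it is carried at most $\kappa$ times.

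Several ingredients have precedents. Usher \cite{Us} proved that a nowhere coisotropic submanifold can be moved to any Hamiltonian isotopic position with arbitrarily small energy; see also Laudenbach and Sikorav \cite{LS}. Dimitroglou Rizell and Sullivan \cite{DRS} move parametrized non-Legendrians by contact Hamiltonians that vanish along them. The new point in theorem \ref{thm:ext} is the bound on the size. Codimension $3$ enters much as it does in Zeeman's unknotting theorem \cite{Ze}. The passage from a quantitative $h$-principle to a homeomorphism by alternating approximations is due to Buhovsky and Opshtein, and lemma \ref{le:spiral} is a dynamical version of their approximation of discs by rapidly winding graphs.

Theorems \ref{thm:iso} and \ref{thm:ext} are proved in section \ref{sec:qh}. Section \ref{sec:homeo} contains the proof of theorem \ref{thm:homeo}, and the answer to the relative Eliashberg-Gromov question for every smooth submanifold.

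\paragraph{Conventions and Notations}
\begin{itemize}
\item $M$ has no boundary, while $N$ may have one. Sizes and $\und$ refer to a fixed distance $d$ that defines the topology of $M$. Thus each statement can be applied to an open subset of $M$ with the restricted distance, which localizes the supports. Norms of vectors refer to an auxiliary Riemannian metric.
\item Homotopies are parametrized by $[0,1]$. An isotopy of embeddings is a smooth family of proper embeddings that is stationary outside a compact subset of $N$. Concatenations are reparametrized so as to be stationary near the junctions.
\item Hamiltonians have compact support. We set $\om(X_H,\cdot)=dH$ and $\{F,G\}=dF(X_G)$, and $\phi_H^t$ is the flow of $H$. Recall that $\phi_H^t\phi_K^t$ is generated by $H_t+K_t\circ(\phi_H^t)^{-1}$, and $(\phi_H^t)^{-1}\phi_K^t$ by $(K_t-H_t)\circ\phi_H^t$.
\item A \emph{hameotopy} \cite{OM} is an isotopy of homeomorphisms which is a uniform limit of flows $(\phi^t_{H_j})$, where the $H_j$ are supported in a common compact set and converge uniformly. Their limit is said to generate it. Its time-$1$ map is a \emph{Hamiltonian homeomorphism}, and in particular a symplectic homeomorphism.
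\item An isotopy has \emph{energy} less than $\delta$ if it is generated by some $H$ with $\|H\|_\infty<\delta$.
\end{itemize}

\section{Quantitative $h$-principle for nowhere coisotropic submanifolds}\label{sec:qh}

We first recall two classical facts, which are needed only for theorem \ref{thm:iso}. We then prove theorem \ref{thm:ext} and deduce theorem \ref{thm:iso}.

\subsection{Standard results on isotopies of embeddings}

The following is the one-parameter, $\cc^0$-dense form of Gromov's $h$-principle for subcritical isotropic embeddings; see \cite{Gr} and \cite[Theorem 12.4.1]{EM}.

\begin{theorem}\label{thm:gromov}
Let $N$ be compact of dimension $k<n$. Let $\rho$ be a homotopy between isotropic embeddings $u_0,u_1:N\to M^{2n}$ that satisfies condition (i) of theorem \ref{thm:iso}. For every $\delta>0$ there is an isotopy $(u_t)$ of isotropic embeddings from $u_0$ to $u_1$ with $\und(u_t,\rho_t)<\delta$ for all $t$.
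\end{theorem}

The usual formal data also include an isotopy of embeddings, and a deformation of its differentials through injective bundle maps to those given by (i). These exist automatically here. Indeed, a generic homotopy is an isotopy since $2k+1<2n$, and the space of $k$-frames in $\R^{2n}$ is $(k+1)$-connected.

To an isotopy of embeddings $(u_t)$ we associate the $1$-forms $\alpha_t:=\om(\partial_tu_t,du_t(\cdot))$ on $N$. They are closed exactly when $u_t^*\om$ is independent of $t$. In that case the flux of the isotopy is $\int_0^1[\alpha_t]\,dt\in H^1(N;\R)$.

\begin{lemma}\label{le:standard}
Let $N$ be compact and $u_t^*\om$ independent of $t$. There are a neighbourhood $U$ of $u_0(N)$ and a smooth family of symplectic embeddings $\Lambda^t:U\to M$ with $\Lambda^t\circ u_0=u_t$. If all the $\alpha_t$ are exact, one can take for $(\Lambda^t)$ a Hamiltonian isotopy of $M$.
\end{lemma}

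\begin{proof}
Extend $\alpha_t$, smoothly in $t$, to a closed form on a tubular neighbourhood of $u_t(N)$. By adding the differential of a function that vanishes on $u_t(N)$, make this form equal to $\om(\partial_tu_t,\cdot)$ at the points of $u_t(N)$. Then integrate the dual vector field. In the exact case the form has a primitive, which we cut off away from $u_t(N)$.
\end{proof}

\subsection{Proof of theorem \ref{thm:ext}}

Let $N$ and $(\phi^t)$ be as in the theorem. We call a function \emph{elementary} if it has the form $ap$, where $a,p\in C_c^\infty(M)$, $a\geq0$, $p_{|N}=0$, and there is $q\in C_c^\infty(M)$ with
$$
q_{|N}=0\qquad\text{and}\qquad \{q,p\}>0\ \text{ on }\supp a .
$$
Real multiples of elementary functions are elementary, since $(p,q)$ can be replaced by $(-p,-q)$. A Hamiltonian $F$ is \emph{admissible} if $[0,1]$ has a finite subdivision such that, on each of its intervals, $F_t=\lambda(t)E$ with $E$ elementary and $\lambda\geq0$ smooth and vanishing near the endpoints.

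The first step is to approximate the inverse of $\phi^t$ by an admissible flow.

\begin{lemma}\label{le:trotter}
For every $\eps>0$ there is an admissible $F$ such that $\und(\phi^t\phi_F^t,\id)<\eps$ for all $t$, and such that $\phi^1\phi_F^1$ is the time-$1$ map of a Hamiltonian isotopy of size and energy less than $\eps$.
\end{lemma}

\begin{proof}
Every $z\in M$ has a neighbourhood $U$ on which $\{q,p\}>0$, for some $p,q\in C^\infty_c(M)$ vanishing on $N$. This is clear if $z\notin N$. If $z\in N$, the vectors $X_p(z),X_q(z)$ can be prescribed arbitrarily in $(T_zN)^\om$, and this space is not isotropic.

Suppose that a Hamiltonian $H$ is supported in such a set $U$. Choose $b\in C_c^\infty(U)$ with $b\geq 0$ and $b=1$ near the supports of the $H_t$. With $a_t:=H_t/\{q,p\}$ we have
$$
H_t=\{bq,a_tp\}-\{q,a_t\}\,p .
$$
The function $bq$ is elementary. For a large constant $C$, $a_tp=(a_t+Cb)p-Cbp$ is a sum of two elementary functions, and the same holds for $\{q,a_t\}p$. By a partition of unity, every Hamiltonian is therefore a finite sum
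$$
H_t=\sum_i\{A_{i,t},B_{i,t}\}+\sum_l E_{l,t},
$$
where $A_{i,t},B_{i,t},E_{l,t}$ are elementary, smooth in $t$, and supported in a fixed compact set. We apply this to the generator $H$ of $f^t:=(\phi^t)^{-1}$.

For autonomous $A,B$, the group commutator of $\phi_A^\sigma$ and $\phi_B^\sigma$, taken in the appropriate order, agrees with $\phi^{\sigma^2}_{\{A,B\}}$ up to $O(\sigma^3)$. For frozen $t$, let $S_{t,\sigma}$ be the product of these commutators for the pairs $(A_{i,t},B_{i,t})$ and of the maps $\phi_{E_{l,t}}^{\sigma^2}$. For $t+\sigma^2\leq 1$, the map
$$
R_{t,\sigma}:=(f^{t+\sigma^2})^{-1}\circ S_{t,\sigma}\circ f^t
$$
is smooth in $(t,\sigma)$ and equals $\id+O(\sigma^3)$. So $\sigma\mapsto R_{t,\sigma}$ is a Hamiltonian isotopy whose generator is $O(\sigma^2)$ in the $\cc^1$ norm, uniformly in $t$. (We normalize this generator to have zero mean on closed components of $M$.)

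Take a large integer $m$, and put $\sigma=m^{-1/2}$ and $t_j=j/m$. Then
\begin{equation}\label{eq:telescope}
S_{t_{j-1},\sigma}\circ\dots\circ S_{t_0,\sigma}=f^{t_j}\circ R_{t_{j-1},\sigma}\circ\dots\circ R_{t_0,\sigma}.
\end{equation}
Let $(R^t)$ be the concatenation that runs through $(R_{t_j,s})_{s\in[0,\sigma]}$ during $[t_j,t_{j+1}]$, at speed $O(1/\sigma)$. Its generator is $O(\sigma)$ in the $\cc^1$ norm. Let $F$ be the admissible Hamiltonian whose flow runs successively through the elementary factors of $S_{t_j,\sigma}$ during $[t_j,t_{j+1}]$. By \eqref{eq:telescope}, $\phi_F^{t_j}=f^{t_j}R^{t_j}$. During each interval $[t_j,t_{j+1}]$ the flow of $F$ moves points by $O(\sigma)$. Hence $\phi_F^t\to f^t$ uniformly as $m\to\infty$, and $\phi^1\phi_F^1=R^1$.
\end{proof}

Fix an admissible $F$, and a compact set $Q$ that contains the supports of the $F_t$. Let $\mathcal B$ be the Fr\'echet space of Hamiltonians $K$ supported in $Q$ such that $K_t$ and $dK_t$ vanish at all points of $N$. For $G\in F+\mathcal B$, a \emph{delayed orbit} of $G$ is a Lipschitz path $y:[0,1]\to M$ such that, almost everywhere,
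$$
\dot y(t)=\mu(t)X_{G_t}(y(t)),\qquad\text{and}\qquad \mu(t)=1\ \text{ if }y(t)\notin N,
$$
for some measurable $\mu:[0,1]\to[0,1]$. These paths will arise as limits of orbits of truncated Hamiltonians.

\begin{lemma}\label{le:delayed}
Let $y$ be a delayed orbit of $G=F+K$, with $K\in\mathcal B$. Then $y^{-1}(N)$ is a finite union of closed intervals, possibly reduced to points, and $y$ is constant on each of them.
\end{lemma}

\begin{proof}
It suffices to work on one interval of the subdivision, where $F_t=\lambda(t)ap$. Let $q$ be associated with $ap$, so that $\{q,p\}\geq c>0$ on $\supp a$. Let $r$ be the minimum of $1$ and the Riemannian distance to $N$. The vector field $Y_t:=\lambda pX_a+X_{K_t}$ vanishes on $N$, so
$$
X_{G_t}=\lambda aX_p+Y_t,\qquad |Y_t|\leq C_0\,r.
$$
Put $\ell(t):=\lambda(t)a(y(t))\geq 0$.

Suppose that $s<t$, that $y(s),y(t)\in N$, and that $y$ avoids $N$ on $(s,t)$. Let $D:=\max_{[s,t]}r\circ y>0$. Since $\mu=1$ on $(s,t)$,
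$$
0=q(y(t))-q(y(s))\geq c\int_s^t\ell-C_1D(t-s),
$$
and therefore
$$
D\leq\int_s^t|\dot y|\leq C_2\int_s^t\ell+C_0D(t-s)\leq C_3D(t-s).
$$
The constants do not depend on $s,t$. Thus $t-s\geq1/C_3$, which proves finiteness.

On an interval where $y$ stays in $N$, we have $\dot y=\mu\ell X_p$ and $0=\frac{d}{dt}q(y)=\mu\ell\{q,p\}$ almost everywhere. Hence $\mu\ell=0$ almost everywhere, and $y$ is constant there.
\end{proof}

The next lemma is the only step of the proof that uses the codimension.

\begin{lemma}\label{le:generic}
For a dense set of $K\in\mathcal B$, and for every delayed orbit $y$ of $F+K$, the set $y^{-1}(N)$ has at most $\kappa$ components.
\end{lemma}

\begin{proof}
Write $\theta_K^{t,s}:=\phi^t_{F+K}\circ(\phi_{F+K}^s)^{-1}$ and $Z:=N^{\kappa+1}\times[0,1]^{2\kappa}$. A \emph{chain} for $K$ is a point $(x_0,\dots,x_\kappa,s_1,t_1,\dots,s_\kappa,t_\kappa)\in Z$ with $s_1<t_1\leq s_2<\dots\leq s_\kappa<t_\kappa$ such that, for each $i$,
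$$
\theta_K^{t_i,s_i}(x_{i-1})=x_i\qquad\text{and}\qquad z_i:=\theta_K^{m_i,s_i}(x_{i-1})\notin N,\quad\text{where }m_i:=\tfrac12(s_i+t_i).
$$
By lemma \ref{le:delayed}, a delayed orbit for which $y^{-1}(N)$ has more than $\kappa$ components gives a chain: take for $(s_i,t_i)$ the first $\kappa$ gaps between the components. So it is enough to show that a generic $K$ has no chain.

The orbits that occur in a chain are not constant, so they lie in the interior of $Q$. Let $Z_l(K)$ be the set of chains with $t_i-s_i\geq1/l$ and $d(z_i,N)\geq 1/l$ for all $i$. These sets lie in a fixed compact subset of $Z$, and they are defined by conditions that are closed in $\mathcal B\times Z$. Consequently, any open set that contains $Z_l(K)$ also contains $Z_l(K')$ for $K'$ near $K$. In particular $\{K\mid Z_l(K)=\emptyset\}$ is open. By Baire's theorem, it remains to prove that this set is dense.

Fix $K\in\mathcal B$, and consider the map
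$$
\mathrm{ev}:\mathcal B\times Z\to (M\times M)^\kappa,\qquad (K',x,s,t)\mapsto\big(\theta_{K+K'}^{t_i,s_i}(x_{i-1}),\,x_i\big)_{1\leq i\leq\kappa}.
$$
It sends the chains for $K+K'$ into $\Delta^\kappa$, where $\Delta$ is the diagonal. At a chain for $K$, the derivative of $\theta_K^{t_i,s_i}(x_{i-1})$ in the direction $K'$ is
$$
\int_{s_i}^{t_i}d\theta_K^{t_i,\tau}\Big(X_{K'_\tau}\big(\theta_K^{\tau,s_i}(x_{i-1})\big)\Big)\,d\tau .
$$
Take $K'_\tau=\lambda(\tau)g$, where $g$ is supported near $z_i$ in $Q\setminus N$, and $\lambda$ is a bump function of integral $1$ concentrated near $m_i$. Since $X_g(z_i)$ is arbitrary, the integral can be made close to any given vector. By linearity, the variations supported in the time interval $(s_i,t_i)$ produce every vector. They do not affect the other components of $\mathrm{ev}$, because the intervals $(s_j,t_j)$ are disjoint. So at each chain, the derivative of $\mathrm{ev}$ in the directions of $\mathcal B$ is transverse to $\Delta^\kappa$.

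By compactness of $Z_l(K)$, there are a ball $B$ about $0$ in a finite-dimensional subspace of $\mathcal B$, and an open set $O\supset Z_l(K)$, such that the derivative of $\mathrm{ev}$ in the directions of $B$ is transverse to $\Delta^\kappa$ at each point of $\mathrm{ev}^{-1}(\Delta^\kappa)\cap(B\times O)$. This set is thus a manifold with corners, of dimension
$$
\dim B+(\kappa+1)k+2\kappa-2n\kappa=\dim B+k-\kappa(2n-k-2)<\dim B .
$$
Its projection to $B$ has measure zero. For small $K'\in B$ outside this projection, $Z_l(K+K')$ is contained in $O$, and hence is empty.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:ext}]
Put $\eps:=\delta/(2\kappa+3)$ and take $F$ from lemma \ref{le:trotter}. Let $G:=F+K$, with $K$ given by lemma \ref{le:generic}, and let $\theta^t:=\phi_G^t$. The isotopy $(\phi_F^t)^{-1}\theta^t$ is generated by $K_t\circ\phi_F^t$. So if $K$ is small enough, we still have
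\begin{equation}\label{eq:close}
\und(\phi^t\theta^t,\id)<\eps\ \text{ for all }t,\qquad \phi^1\theta^1=R^1,
\end{equation}
for a Hamiltonian isotopy $(R^t)$ of size and energy less than $\eps$.

\medskip\noindent{\bf The truncation.}
Choose a smooth $\chi:\R\to[-1,1]$ with $0\leq\chi'\leq1$ and $\chi(s)=s$ near $0$. For $\nu\geq1$, let $\beta_\nu:M\to[0,1]$ be smooth, equal to $1$ near $N$, and supported within distance $1/\nu$ of $N$. Then choose $\eta_\nu>0$ with $\eta_\nu(1+\max_Q|X_{\beta_\nu}|)\to 0$, and define
$$
G^\nu_t:=\eta_\nu\,\beta_\nu\,\chi(G_t/\eta_\nu),\qquad \Theta_\nu^t:=\phi^t_{G-G^\nu},\qquad \psi_\nu^t:=(\theta^t)^{-1}\Theta_\nu^t.
$$
All of these are supported in $Q$. Since $G$ vanishes on $N$, we have $G^\nu=G$ near $N$, so $\Theta^t_\nu=\id$ near $N$. The isotopy $(\psi_\nu^t)$ is generated by $-G_t^\nu\circ\theta^t$, which is bounded by $\eta_\nu$. Finally,
\begin{equation}\label{eq:field}
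X_{G_t-G_t^\nu}=\big(1-\beta_\nu\chi'(G_t/\eta_\nu)\big)X_{G_t}-\eta_\nu\chi(G_t/\eta_\nu)X_{\beta_\nu},
\end{equation}
and the last term tends uniformly to $0$.

\medskip\noindent{\bf The size estimate.}
We claim that
\begin{equation}\label{eq:limsup}
\limsup_{\nu\to\infty}\ \size(\psi_\nu)\leq\size_\kappa\big(\theta^{-1}_{|N}\big).
\end{equation}
Pass to a subsequence that realizes the upper limit, and choose $z_\nu\in Q$ whose trajectory under $\psi_\nu$ has maximal diameter. Put $y_\nu(t):=\Theta_\nu^t(z_\nu)$, and let $\mu_\nu(t)\in[0,1]$ be the coefficient of $X_{G_t}$ in \eqref{eq:field} at the point $y_\nu(t)$. The paths $y_\nu$ are uniformly Lipschitz. After a further extraction, $y_\nu\to y$ uniformly and $\mu_\nu\to\mu$ weakly in $L^2$. Passing to the limit in the integrated equation, in charts, gives $\dot y=\mu X_{G_t}(y)$. If $y(t)\notin N$, then $\mu_\nu=1$ on a fixed neighbourhood of $t$ for all large $\nu$. So $y$ is a delayed orbit of $G$.

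By lemmas \ref{le:delayed} and \ref{le:generic}, $y^{-1}(N)$ consists of at most $\kappa$ disjoint intervals $J_i$, and $y$ has a constant value $x_i\in N$ on $J_i$. The trajectories $\psi^t_\nu(z_\nu)$ converge uniformly to $\gamma(t):=(\theta^t)^{-1}(y(t))$. Outside the $J_i$, the path $y$ follows the flow $\theta^t$, so $\gamma$ is locally constant. On $J_i$ we have $\gamma(t)=(\theta^t)^{-1}(x_i)$. Given $s<t$, write $[s_i,t_i]$ for the nonempty sets $J_i\cap[s,t]$. Then
$$
d(\gamma(s),\gamma(t))\leq\sum_i d\big((\theta^{s_i})^{-1}(x_i),(\theta^{t_i})^{-1}(x_i)\big)\leq\size_\kappa\big(\theta^{-1}_{|N}\big),
$$
which proves \eqref{eq:limsup}.

\medskip\noindent{\bf Conclusion.}
By \eqref{eq:close}, $\und((\theta^t)^{-1},\phi^t)<\eps$. So for large $\nu$, the isotopy $(\psi_\nu^t)$ has energy less than $\eps$ and size less than $\size_\kappa(\phi_{|N})+(2\kappa+1)\eps$. Set
$$
\Phi^t:=\phi^t\circ\Theta_\nu^t=(\phi^t\theta^t)\circ\psi_\nu^t,\qquad \Psi^t:=R^t\circ\psi_\nu^t.
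$$
Both are $\eps$-close to $\psi_\nu^t$, which gives the bound on their sizes. Property a) holds because $\Theta_\nu^t=\id$ near $N$. Property b) follows from \eqref{eq:close}, since the energy of $(\Psi^t)$ is less than $2\eps$.
\end{proof}

\subsection{Hamiltonian approximation of smooth isotopies}

We now cut an isotopy into simple pieces, which can be approximated by explicit Hamiltonian flows. Let $D(r)\subset\C$ be the open disc of radius $r$. An isotopy of embeddings $(u_s)$ is a \emph{slide} if there is an open subset of $M$, symplectically identified with a product $P\times D(r)$, such that:
\begin{itemize}
\item $u_0(N)\cap(P\times D(r))$ is contained in $P=P\times\{0\}$;
\item $u_s=\zeta^s\circ u_0$ on $u_0^{-1}(P)$, and $u_s=u_0$ elsewhere. Here $(\zeta^s)$ is the flow on $P$ of a vector field $f_sX_g$, where $g:P\to(0,\infty)$ is smooth and $f\in C_c^\infty([0,1]\times P)$.
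\end{itemize}
A slide need not preserve the form $u_s^*\om$.

\begin{lemma}\label{le:slides}
Let $(u_t)$ be an isotopy of nowhere coisotropic embeddings of codimension at least $3$, and $\delta>0$. There is a concatenation $(v_t)$ of finitely many slides of nowhere coisotropic embeddings with $v_0=u_0$, $v_1=u_1$ and $\und(v_t,u_t)<\delta$ for all $t$.
\end{lemma}

\begin{proof}
A subspace $T\subset\R^{2n}$ fails to be coisotropic exactly when $T^\om$ contains a symplectic plane, that is, when $T$ lies in a symplectic subspace of codimension $2$. Suppose that this holds and that $\dim T\leq2n-3$. Then the vectors $e\notin T$ for which $T\oplus\R e$ is not coisotropic form a nonempty open set. We can therefore choose a basis of $\R^{2n}$ made of such vectors.

Fix $t_0$, put $u:=u_{t_0}$, and take a Darboux chart centred at a point of $u(N)$. Choose a basis as above for the tangent space $T$ of $u(N)$ at this point. We claim that the point has a neighbourhood $U$ with the following property. If $e$ is a basis vector, $f\in C_c^\infty(U)$ is $\cc^1$-small, and $\xi$ is a diffeomorphism $\cc^1$-close to the identity, then $s\mapsto(\id+sfe)\circ\xi\circ u$ is a slide.

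To see this, choose a symplectic subspace $W=T\oplus W'$ of codimension $2$ with $e\in W'$. Use coordinates $(z_1,z_2,z_3)\in T\oplus W'\oplus W^\om$, and let $B=B_1\times B_2\times B_3$ be a product of balls of the same small radius. For $\xi$ close to the identity, $\xi(u(N))\cap B$ lies in a set
$$
P':=\{z\in B\mid z_3=\gamma(z_1)\},
$$
where $\gamma:B_1\to B_3$ is smooth and has small derivative. (At a boundary point, first extend $u(N)$ slightly.) The submanifold $P'$ is symplectic, contractible, and tangent to $e$. On $P'$, the field $e$ is the Hamiltonian vector field of the restriction of $g:=\om(e,\cdot)+C$, which is positive for large $C$. If $f$ is small and supported in $B$, the isotopy $\id+sfe$ preserves $P'$ and is generated there by $f_sX_g$, where $f_s:=f\circ(\id+sfe)^{-1}$. Choose an open set $P\Subset P'$ containing $P'\cap\supp f$. The symplectic neighbourhood theorem gives a product $P\times D(r)\subset B$ that meets $P'$ only along $P$. So the claim holds for any $U$ relatively compact in all the $2n$ boxes $B$.

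Let $N'\subset N$ be a compact set outside which $(u_t)$ is stationary, and cover $u(N')$ by finitely many such sets $U_i$. For $t,t'$ near $t_0$, smooth isotopy extension gives $u_t=\xi\circ u$ and $u_{t'}=\xi'\circ u_t$. Here $\xi,\xi'$ are supported in a fixed compact subset of $\bigcup U_i$, and they tend to the identity in $\cc^1$ as $t,t'\to t_0$. By the usual fragmentation with a partition of unity, $\xi'$ is a product of a fixed number of $\cc^1$-small diffeomorphisms, each supported in one $U_i$. Write such a factor as $\id+\sum_{l=1}^{2n}f_le_l$ in the chosen basis, and put $\xi_j:=\id+\sum_{l\leq j}f_le_l$. The factor is the product of the maps
$$
\xi_j\circ\xi_{j-1}^{-1}=\id+(f_j\circ\xi_{j-1}^{-1})\,e_j .
$$
By the claim, $u_t$ and $u_{t'}$ are joined by finitely many slides. These stay $\cc^1$-close to $u$, so they are nowhere coisotropic. Compactness of $[0,1]$ finishes the proof.
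\end{proof}

\begin{lemma}\label{le:spiral}
Let $(u_s)$ be a slide. For each $\eps>0$ there is a Hamiltonian isotopy $(A_\eps^s)$, whose generator is supported in a compact set $Q_0$ independent of $\eps$, such that the maps $A_\eps^{s,s'}:=A_\eps^s\circ(A_\eps^{s'})^{-1}$ satisfy
$$
\max_{s,s'\in[0,1]}\und(A_\eps^{s,s'}\circ u_{s'},u_s)<\eps .
$$
\end{lemma}

\begin{proof}
Use coordinates $(y,w)\in P\times D(r)$. Choose $b\in C_c^\infty(P)$ with $b^2=g$ near the supports of the $f_s$, and $\beta\in C_c^\infty(D(r))$ equal to $1$ on $D(r/2)$. For small $\lambda>0$, put
$$
H_s(y,w):=\beta(w)f_s(y)\big(b(y)^2-\lambda^{-2}|w|^2\big),\qquad \Sigma:=\{|w|=\lambda|b(y)|\}\subset P\times D(r/2).
$$
The last factor of $H_s$ vanishes on $\Sigma$, so at the points of $\Sigma$ we have
$$
X_{H_s}=f_sX_g-\lambda^{-2}f_sX_{|w|^2}.
$$
The first term preserves $b^2$, and the second only rotates $w$. Hence $\phi_H^s$ preserves $\Sigma$, and there it acts on the coordinate $y$ by $\zeta^s$.

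Let $T_\lambda$ be the time-$\lambda$ map of the Hamiltonian $\beta(w)b(y)\,\mathrm{Im}\,w$. It sends $(y,0)$ to $(y,\lambda b(y))\in\Sigma$, and it tends uniformly to the identity as $\lambda\to0$. Put $A^s:=T_\lambda^{-1}\phi_H^sT_\lambda$. Then
$$
A^{s,s'}(y,0)=T_\lambda^{-1}\big(\zeta^s(\zeta^{s'})^{-1}(y),\,w'\big)\qquad\text{with }|w'|\leq\lambda\max|b| .
$$
All points outside $Q_0:=\supp b\times\supp\beta$ are fixed. So any small enough $\lambda$ works.
\end{proof}

\begin{prop}\label{prop:approx}
Let $N$ be compact, $(u_t)$ an isotopy of nowhere coisotropic embeddings of codimension at least $3$, and $\delta>0$.
\begin{itemize}
\item[a)] There is a Hamiltonian isotopy $(\phi^t)$ with $\und(\phi^t\circ u_0,u_t)<\delta$ for all $t$.
\item[b)] If $u_t^*\om$ is independent of $t$ and $(u_t)$ has zero flux, we can also require $\phi^1\circ u_0=u_1$.
\end{itemize}
\end{prop}

\begin{proof}
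a) By lemma \ref{le:slides} we may assume that $(u_t)$ is a concatenation of slides. Apply lemma \ref{le:spiral} to each of them, starting from the last, and concatenate the resulting flows. At each stage the later flows are already fixed and are uniformly continuous. So the new error can be chosen so small that it stays as small as we wish under these flows.

b) We may assume that $(u_t)$ is stationary near $t=0,1$, so that $a(t):=\int_0^t[\alpha_s]\,ds$ vanishes near $t=0,1$. Identify $N$ with $u_0(N)$. Take $\Lambda^t:U_0\to M$ from lemma \ref{le:standard}, where $U_0$ is a tubular neighbourhood of $N$. Choose closed forms on $U_0$ that represent a basis $(e_j)$ of $H^1(N;\R)$. After rescaling them, the flows of the dual vector fields are defined near $N$ for all times in $[-1,1]$. We can write
$$
-a(t)=\sum_{i=1}^m\tau_i(t)\,c_i,
$$
where each $c_i$ is one of the classes $\pm e_j$, and the $\tau_i:[0,1]\to[0,1]$ are smooth and vanish at $0$ and $1$. Indeed, each coordinate of $a$ is a difference of two nonnegative smooth functions vanishing at $0$ and $1$, and each of these can be split into many equal parts.

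Let $\xi_i^\tau$ be the local flow that corresponds to $c_i$. By a), there is a Hamiltonian isotopy $(B_i^\tau)$ of $U_0$ whose restriction to $N$ is arbitrarily close to that of $(\xi_i^{-\tau})$. Then $\Xi_i^\tau:=\xi_i^\tau\circ B_i^\tau$ is a family of symplectic embeddings of a thin tubular neighbourhood $U_i$ of $N$. It starts at the inclusion, stays arbitrarily $\cc^0$-close to it, and has flux $\tau c_i$ over $[0,\tau]$. Making these choices in the order $i=1,\dots,m$, we can arrange that $\Xi_i^\tau(U_i)\subset U_{i-1}$ and that
$$
v_t:=\Lambda^t\circ\Xi_1^{\tau_1(t)}\circ\dots\circ\Xi_m^{\tau_m(t)}\circ u_0
$$
is $\delta$-close to $u_t$. We have $v_0=u_0$ and $v_1=u_1$. By the chain rule, the closed $1$-form associated with $(v_t)$ has class $[\alpha_t]+\sum_i\tau_i'(t)c_i=0$. By lemma \ref{le:standard}, $(v_t)$ is induced by a Hamiltonian isotopy.
\end{proof}

\subsection{Proof of theorem \ref{thm:iso}}

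Since $k<n$ and $n\geq2$, every embedding of $N$ is nowhere coisotropic and has codimension at least $3$. Moreover $\kappa=1$ if $k\leq n-2$, and $\kappa=2$ if $k=n-1$.

Let $\eps>0$. Theorem \ref{thm:gromov} gives an isotopy $(u_t)$ of isotropic embeddings from $u_0$ to $u_1$ that is $\eps$-close to $\rho$. For small $\eps$ it is homotopic to $\rho$ with fixed ends, so it has zero flux. Proposition \ref{prop:approx} b) gives a Hamiltonian isotopy $(\phi^t)$ with $\phi^1\circ u_0=u_1$ and $\und(\phi^t\circ u_0,\rho_t)<2\eps$. In particular $\size_\kappa(\phi\circ u_0)\leq\size_\kappa(\rho)+4\kappa\eps$. Now apply theorem \ref{thm:ext} to $u_0(N)$, with $\eps$ in place of $\delta$. The resulting isotopy $(\Psi^t)$ has energy less than $\eps$ and satisfies
$$
\Psi^1\circ u_0=u_1,\qquad \und(\Psi^t\circ u_0,\rho_t)<3\eps,\qquad \size(\Psi)<\size_\kappa(\rho)+(4\kappa+1)\eps .
$$
It suffices to take $\eps<\delta/9$. \qed

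\begin{rem}\label{rk:two}
For $k=n-1$, one cannot replace $\size_2(\rho)$ in theorem \ref{thm:iso} by $c\size(\rho)$ with $c<2$. Let $L_1,L_2$ be two copies of $S^{n-1}\times\R$, and let $M$ be the plumbing of their open disc cotangent bundles at one point of height $1/2$. Let $N=S^{n-1}\sqcup S^{n-1}$, and let $\rho_t$ parametrize the two spheres of height $t$. Conditions (i) and (ii) hold because the $L_i$ are Lagrangian.

Denote by $L_i^-$ and $L_i^+$ the parts of $L_i$ of height $\leq0$ and $\geq1$. Let $\Psi$ be a compactly supported diffeomorphism with $\Psi\circ\rho_0=\rho_1$. The locally finite mod $2$ cycle $\Psi(L_i^-)+L_i^+$ differs from $L_i$ by a compact cycle, and $H_n(M;\Z/2)=0$. Since $L_1\cdot L_2=1$, the two cycles $\Psi(L_i^-)+L_i^+$ must meet. So $\Psi$ sends a point of $L_1^-$ into $L_2^+$, or a point of $L_2^-$ into $L_1^+$.

Now choose a continuous $f:M\to[-1,1]$ such that $(-1)^if$ is nonnegative on $L_i$ and equal to $1$ on $L_i^\pm$. Take $d(z,z'):=|f(z)-f(z')|+\eps\, d_0(z,z')$, where $d_0\leq 1$ is a distance defining the topology. Then $\size(\rho)\leq1+\eps$, whereas $\und(\Psi,\id)\geq2$. This example does not decide whether the factor $2$ is needed for discs in non-convex open subsets of $\C^n$.
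\end{rem}

\section{Action of Hamiltonian homeomorphisms on nowhere coisotropic submanifolds}\label{sec:homeo}

\subsection{Taking an embedding to an isotopic one}

We now prove theorem \ref{thm:homeo}. The main case is that of a single slide $(u_s)$ of nowhere coisotropic embeddings of codimension at least $3$. Put $N_i:=u_i(N)$ for $i=0,1$. Take $A_\eps^s$ and $Q_0$ from lemma \ref{le:spiral}, and write $a_\eps:=A_\eps^1$. Fix a relatively compact open set $O\supset Q_0$, and let
$$
O_i(\eps):=\{z\in O\mid d(z,N_i)<\eps\}.
$$
Theorem \ref{thm:ext} lets us pass from one approximation $a_\eps$ to a much finer one by a small isotopy, at either end of the slide.

\begin{lemma}\label{le:compare}
Let $\eps>0$. For every small enough $\eps'>0$ and for $i=0,1$, there is a Hamiltonian isotopy $(\psi^t)$ of $O_i(\eps)$, of size less than $2\kappa\eps$ and energy less than $\eps$, such that
$$
\psi^1=a_\eps^{-1}\circ a_{\eps'}\ \text{ near }N_0\quad\text{if }i=0,\qquad\quad \psi^1=a_\eps\circ a_{\eps'}^{-1}\ \text{ near }N_1\quad\text{if }i=1 .
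$$
\end{lemma}

\begin{proof}
Consider the Hamiltonian isotopy $s\mapsto A_\eps^{i,s}\circ A_{\eps'}^{s,i}$, where $s$ runs from $i$ to $1-i$. It starts at the identity and ends at the required map. As $\eps'\to0$, its composition with $u_i$ converges uniformly to $A_\eps^{i,s}\circ u_s$, which is $\eps$-close to $u_i$. So for small $\eps'$, it keeps each point of $N_i$ at distance less than $\eps$ from its initial position. Its generator is supported in $Q_0$. We can therefore cut this generator off so that it has compact support in $O_i(\eps)$, without changing the isotopy near $N_i$. The restriction of the isotopy to $N_i$ has size less than $2\eps$. Now apply theorem \ref{thm:ext} to the submanifold $N_i\cap O$ of $O_i(\eps)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:homeo}]
We first treat a slide, leaving aside the bounds on size and energy.

\medskip\noindent{\bf The induction.}
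We construct numbers $\eps_j>0$ and Hamiltonian isotopies $(h_j^t)$, with generators $H_j$ supported in $O$, such that
\begin{equation}\label{eq:ind}
h_j^1=a_{\eps_j}\ \text{ near }N_0\ \text{ for even }j,\qquad (h_j^1)^{-1}=a_{\eps_j}^{-1}\ \text{ near }N_1\ \text{ for odd }j .
\end{equation}
Start with a small $\eps_0$ and $h_0^t:=A_{\eps_0}^t$. Given $\eps_j$ and $(h_j^t)$, choose $\eps_{j+1}\leq\eps_j/2$ so small that:
\begin{itemize}
\item[(1)] lemma \ref{le:compare} applies to $(\eps,\eps')=(\eps_j,\eps_{j+1})$;
\item[(2)] the open neighbourhood in \eqref{eq:ind} contains $a_{\eps_{j+1}}^{-1}(N_1)$ if $j$ is even, and $a_{\eps_{j+1}}(N_0)$ if $j$ is odd;
\item[(3)] for all $t$, each of $h_j^t$, $(h_j^t)^{-1}$ and $H_{j,t}$ varies by less than $\eps_j$ between any two points at distance at most $2\kappa\eps_{j+1}$.
\end{itemize}
Condition (2) can be met because $a_\eps^{-1}\circ u_1\to u_0$ and $a_\eps\circ u_0\to u_1$ uniformly as $\eps\to0$, with equality outside a fixed compact subset of $N$.

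Let $(\psi_j^t)$ be given by lemma \ref{le:compare}, with $i=1$ for even $j$ and $i=0$ for odd $j$, and let $K_j$ be its generator. Define
$$
h_{j+1}^t:=(\psi_j^t)^{-1}\circ h_j^t\ \text{ for even }j,\qquad h_{j+1}^t:=h_j^t\circ\psi_j^t\ \text{ for odd }j .
$$
For even $j$, condition (2) gives $\psi_j^1=h_j^1\circ a_{\eps_{j+1}}^{-1}$ near $N_1$. For odd $j$, it gives $\psi_j^1=(h_j^1)^{-1}\circ a_{\eps_{j+1}}$ near $N_0$. In both cases \eqref{eq:ind} holds for $j+1$.

\medskip\noindent{\bf Convergence.}
All the estimates below are uniform in $t$, which we omit. For even $j$ we have $h_{j+2}=\psi_j^{-1}h_j\psi_{j+1}$, so by (3),
$$
\und(h_{j+1},h_j)\leq2\kappa\eps_j,\qquad \und(h_{j+2},h_j)\leq(2\kappa+1)\eps_j .
$$
For odd $j$ we have $h_{j+1}^{-1}=\psi_j^{-1}h_j^{-1}$ and $h_{j+2}^{-1}=\psi_j^{-1}h_j^{-1}\psi_{j+1}$, so the same estimates hold for the inverses. Hence both $(h_j)$ and $(h_j^{-1})$ converge uniformly. The limits are inverse to each other, so $h^t:=\lim h_j^t$ is an isotopy of homeomorphisms. For odd $j$ we also have
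$$
H_{j+2}=(H_j+K_j\circ h_j^{-1}-K_{j+1})\circ\psi_{j+1},
$$
so $\|H_{j+2}-H_j\|_\infty\leq3\eps_j$, again by (3). Thus $(h^t)$ is a hameotopy.

By \eqref{eq:ind}, $h^1\circ u_0=\lim a_{\eps_{2j}}\circ u_0=u_1$. Summing the estimates over even $j$ gives $\und(h^t,h_0^t)\leq(4\kappa+2)\eps_0$. So $\und(h^t\circ u_0,u_t)<(4\kappa+3)\eps_0$, which is as small as we wish.

Let $Z\subset M\setminus N_0$ be compact. Then $h^1(Z)$ is disjoint from $N_1$. For large $j$, the set $Z$ misses $O_0(\eps_j)$ and $h_j^1(Z)$ misses $O_1(\eps_j)$, so $h_{j+1}^1=h_j^1$ on $Z$. Therefore $h^1$ is a symplectic diffeomorphism from $M\setminus N_0$ to $M\setminus N_1$.

\medskip\noindent{\bf The general case.}
Let $(u_t)$ be any isotopy as in the theorem, and $\eps>0$. By lemma \ref{le:slides} and concatenation, there is a hameotopy $(g^t)$ such that $g^1\circ u_0=u_1$, $\und(g^t\circ u_0,u_t)<\eps$, and $g^1$ is a symplectic diffeomorphism outside $u_0(N)$. Write $g^t=\lim\phi_{G_j}^t$, where $G_j\to G$ uniformly. The hameotopy $g^t\circ(\phi^t_{G_j})^{-1}$ is generated by
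$$
G_t-G_{j,t}\circ\phi_{G_j}^t\circ(g^t)^{-1},
$$
which tends uniformly to $0$ because $G$ is uniformly continuous. So for large $j$ and $\phi^t:=\phi_{G_j}^t$, the hameotopy $g^t(\phi^t)^{-1}$ is $\eps$-close to the identity and has energy less than $\eps$. In particular $\und(\phi^t\circ u_0,u_t)<2\eps$.

Apply theorem \ref{thm:ext} to $(\phi^t)$ and $u_0(N)$, with $\eps$ in place of $\delta$, and set
$$
h^t:=g^t\circ(\phi^t)^{-1}\circ\Psi^t .
$$
The symplectic diffeomorphism $(\phi^1)^{-1}\Psi^1$ is the identity near $u_0(N)$, so $h^1$ has both properties of $g^1$ listed above. Moreover $(h^t)$ has energy less than $2\eps$, and
$$
\und(h^t\circ u_0,u_t)<4\eps,\qquad \size(h)<\size_\kappa(u)+(4\kappa+3)\eps .
$$
The theorem follows by taking $\eps$ small.
\end{proof}

\subsection{The relative Eliashberg-Gromov question}

Buhovsky and Opshtein asked for which submanifolds the Eliashberg-Gromov theorem remains true \cite[Question 3]{BO1}, \cite[Question 1]{BO2}.

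\begin{question}\label{q:eg}
Let $N\subset(M^{2n},\om)$ be a smooth submanifold. Does $(h_{|N})^*\om=\om_{|N}$ hold for every symplectic homeomorphism $h$ whose restriction to $N$ is a smooth embedding?
\end{question}

They proved that the answer is positive when $N$ has codimension $2$ and, using \cite{HLS}, when $N$ is coisotropic \cite[section 1.2]{BO1}. For discs on which $\om$ has constant rank, \cite[Theorem 3]{BO2} decides every case except that of dimension $2n-3$ and corank $1$. Theorem \ref{thm:homeo} shows that this case is flexible, and it needs no assumption on the rank.

\begin{thm}\label{thm:eg}
The answer to question \ref{q:eg} is positive if and only if $\dim N\leq1$, or $\dim N\geq2n-2$, or $N$ is coisotropic. In all other cases there are counterexamples that are Hamiltonian homeomorphisms supported in arbitrarily small balls.
\end{thm}

\begin{proof}
There is nothing to prove if $\dim N\leq1$. Open subsets and hypersurfaces are coisotropic, so the other positive cases are the results of \cite{BO1} just quoted.

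Assume that $2\leq\dim N\leq2n-3$ and that $N$ is not coisotropic. Then $T_zN$ is not coisotropic at some interior point $z$. Choose a small Darboux ball $V$ about $z$ in which $N\cap V$ is properly embedded and nowhere coisotropic. Pick a vector $e\notin(T_zN)^\om$. Since $\dim N\geq2$, there is a $\cc^1$-small function $f\in C_c^\infty(V)$ such that $df$ and $\om(e,\cdot)$ are linearly independent on $T_zN$. The maps $u_t(x):=x+tf(x)e$ form an isotopy of nowhere coisotropic embeddings of $N\cap V$ into $V$, and
$$
u_1^*\om-\om_{|N}=\big(df\wedge\om(e,\cdot)\big)_{|N}
$$
does not vanish at $z$. Apply theorem \ref{thm:homeo} in $V$, and extend $h^1$ by the identity.
\end{proof}

In the previously open case, theorem \ref{thm:homeo} gives more. The time-$1$ map of any compactly supported smooth isotopy of $\C^{n-2}\times\R\times\{0\}$ extends to a Hamiltonian homeomorphism of $\C^n$.

\begin{rem}\label{rk:codim}
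The submanifold $N=\C^{n-1}\times\{0\}\subset\C^n$, with $n\geq2$, is nowhere coisotropic, and question \ref{q:eg} has a positive answer for it. So theorem \ref{thm:homeo} fails in codimension $2$. Theorem \ref{thm:ext} fails there too, whatever integer is taken for $\kappa$. Indeed, lemma \ref{le:spiral} holds in codimension $2$, and our treatment of a single slide uses the codimension only through theorem \ref{thm:ext}. Applied to a slide of $N$ that does not preserve $\om_{|N}$, it would contradict this positive answer.
\end{rem}

\end{document}
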